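\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Equidistribution of Maa{\ss} forms on vertical geodesics}
\author{Claude}
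\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be a Hecke--Maa{\ss} cusp form on the modular surface and let $x$ be a real number. Young conjectured an asymptotic formula, as the eigenvalue grows, for the $L^2$-mass of $u$ along the geodesic from $x$ to the cusp. For irrational $x$ it says that the mass equidistributes. Assuming GRH, or merely a zero-free strip of fixed width, we prove this formula uniformly in $x$, with a logarithmic rate. Unconditionally, it holds for all $x$ at once outside a sparse set of forms.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
The mass of a Hecke--Maa{\ss} cusp form of large eigenvalue is evenly spread over the modular surface, by the theorems of Lindenstrauss \cite{Lin} and Soundararajan \cite{Sou10}. A curve has measure zero, so this does not determine how much mass it carries. This article answers that question for all geodesics running into the cusp, under a hypothesis on zeros of $L$-functions.

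Let $u$ be a real-valued Hecke--Maa{\ss} cusp form for $\SL_2(\Z)$ with Laplace eigenvalue $1/4+T^2$, Hecke eigenvalues $\lambda(n)$ and parity $w_u=\pm1$. We normalize $u$ to have mean square one for the invariant probability measure. For $(a,q)=1$, let $B_q(u)$ be the mean value of $e(an/q)$ with respect to the weights $\lambda(n)^2$. This is a finite Euler product, written down in \eqref{eq:Bq}, with $B_1(u)=1$ and $B_q(u)\ll q^{-1/2}$.\footnote{For a prime $p$ one finds $B_p(u)=(\lambda(p^2)-p^{-1})/(p+1)$. The special case displayed in the introduction of the arXiv version of \cite{You18} has $1+\lambda(p)$ in place of $\lambda(p^2)$, which we take to be a misprint.}

Given $x\in\R$ and a parameter $D$ with $(\log T)^2\le D\le T(\log T)^{-2}$, Dirichlet's theorem lets us write
\begin{equation}\label{eq:dirichlet}
2x=\frac aq+\theta,\qquad (a,q)=1,\quad 1\le q\le D,\quad |\theta|\le \frac1{qD}.
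\end{equation}
Young \cite[Conj.~1.3]{You18} made the following prediction, with $D$ a small power of $T$, and expected it to be uniform in $x$.

\begin{conj}\label{conj}
For every real-valued $\psi\in C_c^\infty(0,\infty)$, as $T\to\infty$,
\begin{equation}\label{eq:conj}
\int_0^\infty\psi(y)^2u(x+iy)^2\frac{dy}y=\int_0^\infty\psi(y)^2\Big(1+w_uB_q(u)J_0\Big(\frac{\theta T}{y}\Big)\Big)\frac{dy}y+o(1).
\end{equation}
\end{conj}

If $x$ is a fixed irrational number, then $q\to\infty$ and \eqref{eq:conj} is quantum unique ergodicity on the geodesic. If $x=0$ and $u$ is even, then the density is $2$, and we recover the Maa{\ss} case of Young's earlier conjecture \cite[Conj.~1.1]{You16}.

Most previous work concerns $x=0$. There, Ghosh--Reznikov--Sarnak \cite{GRS} proved the upper bound $O(T^\eps)$, as well as a lower bound on long segments. Sun and Zhang recently obtained the asymptotic formula for a density one set of forms \cite{SZa} and, under the Generalized Lindel\"of Hypothesis (GLH), for all forms, with a power saving \cite{SZb}. Humphries \cite{Hum} has announced a result under GLH for closed geodesics and indicated that the method extends to rational $x$. We know of no earlier proof for any irrational $x$, even under the Generalized Riemann Hypothesis (GRH).

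Our main theorem covers every $x$.

\begin{theorem}\label{thm:grh}
Under GRH, Conjecture~\ref{conj} holds uniformly in $x\in\R$, with error term $O_\psi((\log T)^{-c})$ for an absolute constant $c>0$.
\end{theorem}

The proof does not use the Ramanujan conjecture. Of GRH it needs only a half-plane $\Re s>1-\eta$, for some fixed $\eta>0$, that contains no zeros of the Dirichlet twists of $L(s,u)$ and $L(s,\sym^2u)$, or of $L(s,\sym^ju\times\sym^ju)$ for $j=2,3$. What we take from this hypothesis can be verified for most forms.

\begin{theorem}\label{thm:uncond}
There is a set of forms, containing $O_\eps(X^{5/3+\eps})$ of the $\sim X^2/12$ forms with $T\le X$, outside of which \eqref{eq:conj} holds unconditionally, for all $\psi$ and uniformly in $x$, with error term $O_\psi((\log T)^{-c})$.
\end{theorem}

The new feature here is that the exceptional set does not depend on $x$. Young also conjectured that the nodal set eventually meets every vertical segment. One has to stay away from the lines $2x\in\Z$ for odd forms, which vanish there. Write $\|\cdot\|$ for the distance to the nearest integer.

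\begin{cor}\label{cor:sign}
Let $0<y_1<y_2$. Assume GRH, or exclude the forms in the set of Theorem~\ref{thm:uncond}. There are constants $T_0$ and $K$, depending on $y_1,y_2$, such that for $T\ge T_0$ the function $y\mapsto u(x+iy)$ changes sign in $(y_1,y_2)$, for every $x$ if $u$ is even, and for every $x$ with $\|2x\|\ge K/T$ if $u$ is odd.
\end{cor}

On the imaginary axis much more is known about sign changes, see \cite{ZenNodal}.

\subsection{Comparison with the Eisenstein case}
Conjecture~\ref{conj} is modelled on a theorem of Young \cite[Thm.~1.1]{You18} for the Eisenstein series $E(z,1/2+iT)$. We keep the frame of his proof. One applies Parseval's formula in $y$ and separates the frequencies $t$ into a \emph{bulk}, where $|t|\le(1-o(1))T$, and an \emph{edge}, where $|t|$ is close to $T$. The edge consists of the waves that travel almost parallel to the geodesic.

In the bulk, Young bounds shifted convolution sums in absolute value by the sieve method of Holowinsky \cite{Hol}, using that the coefficients are at most the divisor function. For cusp forms this would be the Ramanujan conjecture. Huang \cite{Hua} and Zenz \cite{Zen} have recently removed that assumption from Holowinsky's bound when $L(1,\sym^2u)$ is smaller than a negative power of $\log T$. We need a bound for forms whose $L$-value has ordinary size.

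At the edge, Young opens the coefficient $\sum_{ab=n}(a/b)^{iT}$ and applies Poisson summation in $a$ or $b$. He points out that this step has no counterpart for cusp forms. When $x$ is rational, one can appeal to GLH instead, since $\sum\lambda(n)e(nx)n^{-s}$ is then a combination of $L$-functions. When $x$ is irrational, the edge needs a different argument.

\subsection{Proof sketch}
Let $c_u$ be the mean value of $\lambda(n)^2$. Up to constants and smoothing, the restricted mass is
\[
\frac1{c_u}\int_{-T}^T\Big|\sum_{|n|\asymp\sqrt{T^2-t^2}}\frac{\lambda(n)e(nx)}{|n|^{1/2+it}}\Big|^2\frac{dt}{\sqrt{T^2-t^2}}.
\]
Consider the range $T-|t|\asymp T/h^2$. The polynomial has length $N=T/h$, which is $h$ times the length of the range. By Gallagher's lemma the contribution is essentially at most
\begin{equation}\label{eq:sketch}
\frac1{c_uN}\int_N^{2N}\Big|\frac1h\sum_{y<n\le y+h}\lambda(n)e(nx)n^{-iT}\Big|^2dy.
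\end{equation}
Cauchy--Schwarz bounds this by $O(1)$, the size of the main term, and there are about $\log T$ dyadic values of $h$.

For small $h$ we take absolute values, which makes $x$ irrelevant. For $j\neq0$, the weights $\lambda(n)^2$ and $\lambda(n+j)^2$ live on almost disjoint sets of integers $n$, and the two sets are told apart by counting prime factors. This saves $(\log T)^{-c}$ on all off-diagonal terms. It settles the bulk, where the diagonal produces both terms in \eqref{eq:conj}, and it settles the edge as long as $\log h\le(\log T)^{c/2}$.

For larger $h$ we split off a prime factor $p$ of $n$ with $(\log T)^{A}<p\le h^{1/4}$, following Matom\"aki--Radziwi{\l}{\l} \cite{MR}. As in Matom\"aki--Radziwi{\l}{\l}--Tao \cite{MRT}, the resulting bilinear sum is small on minor arcs by Vinogradov's method. On major arcs it is small by the zero-free strip. The integers with no such prime factor have density about $\log\log T/\log h$, and they bring \eqref{eq:sketch} down to
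\[
\Big(\frac{\log\log T}{\log h}\Big)^2.
\]
This is summable over the remaining dyadic $h$.

\subsubsection{New aspects of the proof}
\begin{itemize}
\item The square in the last display is essential, since a first power would not be summable. We gain the sieve density once for the counting measure in a short interval and once more for the weights $\lambda(n)^2$.
\item Neither of our two bounds for \eqref{eq:sketch} covers the edge by itself. Their ranges overlap because the zero-free strip controls primes as small as a power of $\log T$.
\item We need no Ramanujan bound, because we only ever sieve one weight $\lambda(n)^2$ at a time. The large deviations of the number of prime factors are bounded through high moments, in the manner of Soundararajan \cite{Sou09}.
\end{itemize}

\begin{rem}
We do not prove Conjecture~\ref{conj} unconditionally for every form. Our argument would fail, for instance, for a form with $\lambda(p)$ close to $0$ for all $p\le T^{1/100}$, and we cannot exclude that such forms exist. We also say nothing about the holomorphic case of \cite[Conj.~1.1]{You16}.
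\end{rem}

\section{Maa{\ss} forms and $L$-functions}
Throughout, $\LL=\log T$ and $T$ is large. Implied constants may depend on $\psi$, $\eps$ and the parameter $\eta$ introduced below, but never on $u$ or $x$.

\subsection{Automorphic facts}
The lifts $\sym^ju$ are automorphic for $j\le4$ \cite{GJ,KSa,Kim}. They are cuspidal, since the exceptions in \cite{GJ,KSb} require a self-twist by a non-trivial Dirichlet character, which is impossible in level one. The Satake parameters of $u$ at $p$ are at most $p^{7/64}$ in absolute value \cite[App.~2]{Kim}, so that
\begin{equation}\label{eq:KS}
|\lambda(p^j)|\le(j+1)p^{7j/64}.
\end{equation}
The series $\sum\lambda(n)^2n^{-s}=\zeta(s)L(s,\sym^2u)/\zeta(2s)$ has residue $c_u=L(1,\sym^2u)/\zeta(2)$ at $s=1$. By \cite{HL} and \cite{Li},
\begin{equation}\label{eq:cu}
\LL^{-1}\ll c_u\ll T^\eps.
\end{equation}

\begin{lemma}\label{lem:fourth}
For $1\le N\le T^2$ we have $\sum_{n\le N}\lambda(n)^4\le N\exp(O(\LL^{1/2}))$.
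\end{lemma}
\begin{proof}
Applying \cite[Lemma~2.3]{ST} to $\sym^4u$ gives $\sum_{p\le T^2}\lambda(p)^8(\log p)/p\ll\LL$, as recorded in \cite[Lemma~2.1]{Hua} and \cite[Lemma~3.1]{Zen}. Since $\sum 1/(p\log p)$ converges, Cauchy--Schwarz yields $\sum_{p\le T^2}\lambda(p)^4/p\ll\LL^{1/2}$. Our sum is at most $N\prod_{p\le N}\sum_j\lambda(p^j)^4p^{-j}$, and the terms with $j\ge2$ are summable over $p$ by \eqref{eq:KS}.
\end{proof}

\subsection{The arithmetic factor}
Put $Z_p=\sum_{j\ge0}\lambda(p^j)^2p^{-j}$. Let $\nu_p$ be the $\Z_p^\times$-invariant probability measure on $\Z_p$ giving mass $\lambda(p^j)^2p^{-j}/Z_p$ to $p^j\Z_p^\times$, and let $\nu=\prod_p\nu_p$, a measure on $\widehat\Z$. We write $\nu(d)=\nu(d\widehat\Z)$, which is multiplicative in $d$. From \eqref{eq:KS} we get $1\le Z_p\ll1$ and
\begin{equation}\label{eq:nu}
\nu(p)=\frac{\lambda(p)^2}p+O(p^{-3/2}),\qquad \nu(p^k)\ll k^2p^{-25k/32}\quad(k\geq1).
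\end{equation}
We define $B_q=B_q(u)=\int e(an/q)\,d\nu(n)$. By invariance we may replace $e(an/q)$ with the Ramanujan sum divided by $\varphi(q)$. Hence $B_q$ is real, independent of $a$ and multiplicative, and
\begin{equation}\label{eq:Bq}
B_{p^k}=\nu(p^k)-\frac{\nu_p(p^{k-1}\Z_p^\times)}{p-1}.
\end{equation}

\begin{lemma}\label{lem:Bq}
We have $B_q\ll q^{-1/2}$. There is an absolute constant $c_0>0$ such that $|B_q|\le1-c_0$ for all $q\ge2$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:nu} and \eqref{eq:Bq}. For the second we may take $q=p^k$. Choose $c_0\le1/2$ with $\nu_p(\Z_p^\times)=1/Z_p\ge c_0$ for all $p$. Then both terms on the right of \eqref{eq:Bq} lie in $[0,1-c_0]$, except possibly for the second one when $q=2$. In that case $B_2=(\lambda(2)^2-3/2)/3\ge-1/2$.
\end{proof}

\subsection{Regular forms}
Let $\mathcal I=(\exp(\LL^{1/4}),\exp(\LL^{3/4})]$ and put
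\[
\Pc=\{p\in\mathcal I:\tfrac32\le\lambda(p)^2\le20\},\qquad \ell=\sum_{p\in\Pc}\frac1p.
\]
For $0<\eta\le1/10$, we call $u$ \emph{$\eta$-regular} if it has the following two properties.
\begin{itemize}
\item[(Z)] For every primitive Dirichlet character $\chi$ of conductor at most $T$, including the trivial one, $L(s,u\otimes\chi)$ and $L(s,\sym^2u\otimes\chi)$ have no zeros in the region
\begin{equation}\label{eq:box}
\Re s>1-\eta,\qquad|\Im s|\le T^3.
\end{equation}
\item[(S)] We have $\ell\ge10^{-4}\log\LL$.
\end{itemize}

\begin{prop}\label{prop:regular}
\begin{enumerate}
\item Suppose that \textup{(Z)} holds and that $L(s,\sym^ju\times\sym^ju)$ has no zeros in \eqref{eq:box} for $j=2,3$. Then $u$ is $\eta$-regular once $T$ is large in terms of $\eta$. In particular, this applies under GRH.
\item All but $O(X^{5/3+\eps})$ forms with $T\le X$ are $10^{-4}$-regular.
\end{enumerate}
\end{prop}

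The proof is given in Section~\ref{sec:regular}.

\section{The Mellin expansion and preliminary reductions}
Fix a real-valued $\psi\in C_c^\infty(0,\infty)$ and put $f(y)=\psi(y)u(x+iy)$. To detect sign changes we allow a shift on the scale of the wavelength, and consider
\[
I(\tau)=\int_0^\infty f(y)f(e^{\tau/T}y)\frac{dy}y.
\]

\subsection{Reduction to a correlation}
All the results in the introduction are consequences of the next statement.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, if $u$ is $\eta$-regular and $a,q,\theta$ satisfy \eqref{eq:dirichlet}, then
\[
I(\tau)=\int_0^\infty\psi(y)^2\Big(J_0(\tau)+w_uB_qJ_0\Big(\sqrt{\tau^2+(\theta T/y)^2}\Big)\Big)\frac{dy}y+O_{\psi,\eta,\tau}(\LL^{-c}).
\]
\end{theorem}

Taking $\tau=0$ and using Proposition~\ref{prop:regular}, we obtain Theorems~\ref{thm:grh} and~\ref{thm:uncond}.

\begin{proof}[Proof of Corollary~\ref{cor:sign}]
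Take $\psi\ge0$ supported in $(y_1,y_2)$ with $\int\psi^2\,dy/y=1$. If there is no sign change, then $I(\tau)\ge0$ for all $\tau$. Choose $K$ so that $|J_0(r)|\le1/8$ for $r\ge K/y_2$. If $|\theta|T\ge K$, then $I(3)<0$ for large $T$, because $J_0(3)<-1/4$.

If $|\theta|T<K$, then our assumption on $x$ means that $u$ is even or $q\ge2$. Thus $1+w_uB_q\ge c_0$ by Lemma~\ref{lem:Bq}. Since $J_0'(r)\ll r^{-1/2}$, for fixed $\tau\geq1$ we have
\[
I(\tau)=(1+w_uB_q)J_0(\tau)+O_{K,y_1}(\tau^{-3/2})+o(1).
\]
This is negative for a large fixed $\tau$ with $J_0(\tau)\le-\frac12\tau^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:D}
If Theorem~\ref{thm:main} holds for one admissible value of $D$, with $c\le1/2$, then it holds for all of them.
\end{lemma}
\begin{proof}
The term containing $B_q$ is $O((q(1+|\theta|T))^{-1/2})$. Let $(a,q,\theta)$ and $(a',q',\theta')$ belong to $D$ and $D'$. If both of the corresponding terms are $O(\LL^{-1/2})$ for this reason, there is nothing to prove. Otherwise we may assume that $q(1+|\theta|T)\le\LL$. Then
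\[
|aq'-a'q|\le qq'(|\theta|+|\theta'|)\le\LL D'/T+\LL/D'<1,
\]
so the two approximations coincide.
\end{proof}

\subsection{Parseval's formula}
The Fourier expansion of $u$ is
\[
u(x+iy)=\rho\sqrt y\sum_{n\ge1}a(n)K_{iT}(2\pi ny),\qquad a(n)=\lambda(n)\big(e(nx)+w_ue(-nx)\big),
\]
where $|\rho|^2=4\cosh(\pi T)/(\pi c_u)$ by the Rankin--Selberg method. With $F(t)=\int_0^\infty f(y)y^{it}\,dy/y$, we have
\begin{equation}\label{eq:parseval}
I(\tau)=\frac1{2\pi}\int_\R|F(t)|^2\cos(\tau t/T)\,dt.
\end{equation}
Let $\widetilde\psi$ be the Mellin transform of $\psi$, which is entire and decays rapidly in vertical strips. The Mellin transform of $\rho K_{iT}(2\pi y)$ is
\[
G(s)=\frac\rho4\pi^{-s}\Gamma\Big(\frac{s+iT}2\Big)\Gamma\Big(\frac{s-iT}2\Big).
\]
Therefore
\begin{equation}\label{eq:F}
F(t)=\sum_{n\ge1}\frac{a(n)\Phi_t(n)}{n^{1/2+it}},\qquad \Phi_t(n)=\frac1{2\pi i}\int_{(\sigma)}\widetilde\psi(-z)G(\tfrac12+it+z)n^{-z}dz,
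\end{equation}
for any $\sigma>-1/2$. For fixed $\sigma\ge-1/4$, Stirling's formula gives
\begin{equation}\label{eq:stirling}
|G(\tfrac12+\sigma+it)|\asymp c_u^{-1/2}\mathcal N(t)^{\sigma-1/2}e^{-\frac\pi2\max(|t|-T,0)},
\end{equation}
where $\mathcal N(t)=(1+|T+t|)^{1/2}(1+|T-t|)^{1/2}$. We note that
\begin{equation}\label{eq:slow}
(1+|v|)^{-1}\le\mathcal N(t+v)/\mathcal N(t)\le1+|v|.
\end{equation}

\section{A random model for shifted convolution sums}
This section is motivation only, and the proofs do not depend on it.

Pick an integer $n\le N$ with probability proportional to $\lambda(n)^2$. Its residues should follow the law $\nu$. A prime $p\nmid j$ then divides $n$ with probability about $\lambda(p)^2/p$, and it divides $n+j$ with probability about $1/p$. If we pick $n$ according to $\lambda(n+j)^2$ instead, the two probabilities are exchanged. The quantity
\[
\frac1{c_uN}\sum_{n\le N}|\lambda(n)\lambda(n+j)|
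\]
is essentially the Hellinger affinity of these two laws. Affinities multiply over independent coordinates, and the one at $p$ is about $1-(|\lambda(p)|-1)^2/p$. This is the Euler factor in Holowinsky's bound \cite{Hol}, and the Sato--Tate law suggests that the product has size $(\log N)^{16/(3\pi)-2}$.

Any power of the logarithm is enough for us, so we may separate the two laws by a crude statistic. The number of prime factors of $n$ in $\Pc$ has mean at least about $3\ell/2$ under the first law and about $\ell$ under the second. Its fluctuations have size $\sqrt\ell$ in both cases. We make this precise in Section~\ref{sec:moments}.

\section{Analytic tools}
We use two classical estimates (see \cite[Chs.~9 and~13]{IK}). The first is the mean value theorem
\begin{equation}\label{eq:mvt}
\int_{|t-t_0|\le H}\Big|\sum_{n\le N}b(n)n^{-it}\Big|^2dt\ll(H+N)\sum_{n\le N}|b(n)|^2.
\end{equation}
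The second states that, if $|\alpha-a/q|\le q^{-2}$ with $(a,q)=1$, then
\begin{equation}\label{eq:vino}
\sum_{|j|\le J}\min(K,\|j\alpha\|^{-1})\ll(J/q+1)(K+q\log2q).
\end{equation}

\subsection{Sums over primes}
Write $-L'/L(s,\pi)=\sum\Lambda_\pi(n)n^{-s}$.

\begin{lemma}\label{lem:primes}
Let $2\le y\le T^{1/2}$ and suppose that $L(s,\pi)$ has no zeros in \eqref{eq:box}. If $\pi$ is one of the twists in \textup{(Z)} and $|t|\le T^3/2$, then
\[
\sum_{n\le y}\Lambda_\pi(n)n^{-it}\ll y^{1-\eta}\LL^3.
\]
If $\pi=\sym^ju\times\sym^ju$ with $j\in\{2,3\}$, then $\sum_{n\le y}\Lambda_\pi(n)=y+O(y^{1-\eta}\LL^3)$.
\end{lemma}
\begin{proof}
We may take $y\in\frac12+\Z$. Apply Perron's formula on $\Re s=2$, truncated at height $T^2$. As $\Lambda_\pi(n)\ll n^{21/32}\log n$, the error is $O(y^3T^{-2})$. Move the contour to $\Re s=1-\eta+1/\LL$. The new contour stays at distance at least $1/\LL$ from the zeros, so $L'/L(s+it,\pi)\ll\LL^2$ on it \cite[Prop.~5.7]{IK}. We cross a pole only in the second case.
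\end{proof}

Put $P_0=\LL^{100/\eta}$ and assume (Z). The higher prime powers in Lemma~\ref{lem:primes} contribute $O(y^{3/4})$ for the twists in (Z). Since $\lambda(p)^2=1+\lambda(p^2)$, partial summation gives, for $P_0\le R\le R'\le T^{1/3}$,
\begin{equation}\label{eq:mertens}
\sum_{R<p\le2R}\lambda(p)^2\ll R,\qquad\sum_{R<p\le R'}\frac{\lambda(p)^2}p=\log\frac{\log R'}{\log R}+O(1).
\end{equation}
If moreover $R'\le2R$, $q\le P_0$ and $|t|\le T^3/2$, then orthogonality of characters gives
\begin{equation}\label{eq:primeap}
\sum_{\substack{R<p\le R'\\p\equiv r\ (q)}}\lambda(p)p^{-it}\ll R\LL^{-97}.
\end{equation}

\subsection{Verifying regularity}\label{sec:regular}
As in \cite{EMS}, we use a polynomial minorant. Let
\[
U(p)=\lambda(p)^4-\tfrac32\lambda(p)^2-\tfrac1{20}\lambda(p)^6.
\]
Then $U(p)\le400$ if $\frac32\le\lambda(p)^2\le20$, and $U(p)\le0$ otherwise. Hence (S) holds for large $T$ as soon as
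\begin{equation}\label{eq:U}
\sum_{p\in\mathcal I'}\frac{U(p)}p\ge\frac18\log\LL-O(1)
\end{equation}
for some interval $\mathcal I'\subset\mathcal I$.

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
(1) Let $\ell_0=\sum_{p\in\mathcal I}1/p=\frac12\log\LL+O(1)$. By Lemma~\ref{lem:primes},
\[
\sum_{p\in\mathcal I}\frac{\lambda(p^2)}p=O(1),\qquad\sum_{p\in\mathcal I}\frac{\lambda(p^2)^2}p=\ell_0+O(1),\qquad\sum_{p\in\mathcal I}\frac{\lambda(p^3)^2}p\le\ell_0+O(1).
\]
In the second sum the higher prime powers are removed with the bound $7/64$, and in the third they are dropped by positivity. The Hecke relations give $\lambda(p)^4=(\lambda(p^2)+1)^2$ and $\lambda(p)^6=\lambda(p^3)^2+4\lambda(p)^4-4\lambda(p)^2$. So the sum of $U(p)/p$ over $\mathcal I$ is at least $(2-\frac32-\frac5{20})\ell_0-O(1)$, which is \eqref{eq:U}.

(2) It suffices to count forms with $X<T\le2X$. We use the following case of \cite[Lemma~3.1]{HT}: for $n\le4$, $0<\eps\le1$ and large $C$, the $L$-functions of the cuspidal representations of $\GL(n)/\Q$ of analytic conductor at most $C$ have altogether $O(C^\eps)$ zeros with $\Re s\ge1-\eps/150$ and $|\Im s|\le C^{1/11}$. Take $C=(2X)^{33}$ and $\eps=0.015$. In level one, each of $u\otimes\chi$ and $\sym^2u\otimes\chi$ determines $\chi$ by its ramification, and then determines $u$ \cite[Thm.~4.1.2]{Ram}. Thus (Z) fails for $O(X^{1/2})$ forms.

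For (S), let $\mathcal I'=(\exp((\log2X)^{1/4}),\exp((\log X)^{3/4})]$. Cut it into at most $\log X$ blocks, each contained in an interval $(P,2P]$, and let $A_P(u)$ be the sum of $(U(p)-\frac14)/p$ over a block. Then \eqref{eq:U} holds if $|A_P(u)|\le1/\log X$ for all blocks.

Put $k=\lfloor\log X/(3\log2P)\rfloor$, so that $P^k=X^{1/3+o(1)}$ and $k\le(\log X)^{3/4}$. The Hecke relations give $A_P(u)^k=\sum_{n\le X^2}\alpha_n\lambda(n)$ with $\alpha_n$ independent of $u$. If the $\lambda(p)$ are regarded as independent Sato--Tate variables, then the $\lambda(n)$ are orthonormal and the $U(p)-\frac14$ are bounded with mean zero. Hoeffding's inequality therefore gives $\sum\alpha_n^2=\mathbb E(A_P^{2k})\le(O(k)/P)^k$. The spectral large sieve \cite[Thm.~2]{DI} and \eqref{eq:cu} give
\[
\sum_{T\le2X}\Big|\sum_{n\le X^2}\alpha_n\lambda(n)\Big|^2\ll X^{2+\eps}\sum\alpha_n^2.
\]
So the number of forms with $|A_P(u)|>1/\log X$ is at most
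\[
O(X^{2+\eps})\big(O(k)(\log X)^2/P\big)^k\ll X^{5/3+2\eps}.\qedhere
\]
\end{proof}

From now on $u$ is $\eta$-regular and $\delta=\eta/200$.

\subsection{Hecke eigenvalues in progressions}
\begin{lemma}\label{lem:ap}
For $N\ge T^{1/10}$, $q\le T^\delta$ and $r\in\Z$,
\[
\sum_{\substack{n\le N\\n\equiv r\ (q)}}\lambda(n)^2=c_uN\big(\nu(r+q\widehat\Z)+O(T^{-\delta})\big).
\]
\end{lemma}
\begin{proof}
Write $n=n_0n_1$ with $n_0\mid q^\infty$ and $(n_1,q)=1$. For fixed $n_0$, the indicator function of the congruence is $\sum_{\chi\ (q)}c_\chi(n_0)\chi(n_1)$ with $|c_\chi(n_0)|\le1$. The Dirichlet series of our sequence is thus
\[
\sum_{\chi\ (q)}\Big(\sum_{n_0\mid q^\infty}\frac{c_\chi(n_0)\lambda(n_0)^2}{n_0^s}\Big)\frac{L^{(q)}(s,\chi)L^{(q)}(s,\sym^2u\otimes\chi)}{L^{(q)}(2s,\chi^2)},
\]
where the superscript removes the Euler factors at primes dividing $q$. For $\Re s\ge9/10$, these factors and the sum over $n_0$ contribute $O(q^\eps)$ by \eqref{eq:KS}. The only pole there is at $s=1$. It comes from the principal character and has residue $c_u\nu(r+q\widehat\Z)$.

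By (Z) and Littlewood's argument, which combines the Borel--Carath\'eodory and three circles theorems, we have $L(s,\sym^2u\otimes\chi)\ll T^\eps$ for $\Re s=1-\eta/2$ and $|\Im s|\le T$. On this segment the series is therefore $O(q^{3/2}|s|^{1/2}T^\eps)$. Beyond it we use the convexity bound.

The terms are non-negative, so we may replace the condition $n/N\le1$ by smooth majorants and minorants that differ from it on an interval of length $T^{-\delta}$. Their Mellin transforms are $O_A(|s|^{-1}(1+T^{-\delta}|s|)^{-A})$. Moving the contour to $\Re s=1-\eta/2$, we obtain the stated main term and an error
\[
\ll N^{1-\eta/2}T^{2\delta+\eps}\le NT^{-8\delta+\eps}.
\]
This is acceptable by \eqref{eq:cu}.
\end{proof}

\subsection{Splitting off a prime}
Let $P_0\le P\le Q\le\exp(\LL^{9/10})$ and put $\gamma=\log P/\log Q$. Let $\omega(n)$ be the number of primes in $(P,Q]$ dividing $n$, and let $\Rc=\{n:\omega(n)=0\}$. For $g=\lambda$ or $g=\lambda^2$, we define $g^\sharp$ and $g^\flat$ by
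\begin{equation}\label{eq:ramare}
g=g\mathbf 1_\Rc+g^\sharp+g^\flat,\qquad g^\sharp(n)=\sum_{\substack{pm=n\\P<p\le Q}}\frac{g(p)g(m)}{\omega(m)+1}.
\end{equation}
This is Ramar\'e's identity, as used in \cite{MR}.

\begin{lemma}\label{lem:ramare}
An interval of length $h\ge Q^3$ contains $O(\gamma h)$ elements of $\Rc$. For $N\ge T^{1/5}$,
\[
\sum_{n\le N,\ n\in\Rc}\lambda(n)^2\ll\gamma c_uN,\qquad\sum_{n\le N}\big(\lambda^\flat(n)^2+|(\lambda^2)^\flat(n)|\big)\ll c_uN\LL^{-10}.
\]
\end{lemma}
\begin{proof}
The first two claims follow from an upper bound sieve of level $Q^2$ \cite[Lemma~6.3]{IK}. For the weights $\lambda(n)^2$, Lemma~\ref{lem:ap} supplies the density function $\nu(d)$, with total remainder $O(c_uNQ^2T^{-\delta})$. By \eqref{eq:nu} and \eqref{eq:mertens}, the sieve has dimension one and $\prod_{P<p\le Q}(1-\nu(p))\asymp\gamma$.

Below, $p$ and $p'$ run over the primes in $(P,Q]$. By multiplicativity, $g^\flat(n)=0$ unless $p'^2\mid n$ for some $p'$. Since $\omega(m)+1\ge\omega(pm)$, Cauchy--Schwarz shows that both $\lambda^\flat(n)^2$ and $|(\lambda^2)^\flat(n)|$ are $O(\lambda(n)^2+\sum_{pm=n}\lambda(p)^2\lambda(m)^2)$. If $p'^2\mid pm$, then $p'^2\mid m$ or $p\mid m$. By Lemma~\ref{lem:ap}, the last sum in the statement is thus
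\[
\ll c_uN\bigg(\Big(1+\sum_p\frac{\lambda(p)^2}p\Big)\sum_{p'}\nu(p'^2)+\sum_p\frac{\lambda(p)^2}p\nu(p)+Q^2T^{-\delta}\bigg).
\]
By \eqref{eq:KS}, \eqref{eq:nu} and \eqref{eq:mertens}, this is $O(c_uN\LL P^{-9/16})$.
\end{proof}

\subsection{An exponential sum}
The next result evaluates the diagonal. Its minor arc part is a variant of the theorems of Daboussi and Montgomery--Vaughan \cite{MV}.

\begin{prop}\label{prop:diag}
Let $Y=T^{\delta/4}$, and let $a,q,\theta$ satisfy \eqref{eq:dirichlet} with $D=T/Y$. For $T/\LL\le N\le T\LL$,
\[
\sum_{n\le N}\lambda(n)^2e(2nx)=c_uB_q\int_0^Ne(\theta v)\,dv+O(c_uN\LL^{-1/8}).
\]
\end{prop}
\begin{proof}
If $q\le Y$, we apply Lemma~\ref{lem:ap} to each class modulo $q$ and insert $e(n\theta)$ by partial summation. The terms $n\le T^{1/10}$ are negligible, and the error is $O(c_uNq(1+N|\theta|)T^{-\delta})=O(c_uNT^{-\delta/2})$.

If $q>Y$, the main term is negligible by Lemma~\ref{lem:Bq}. Apply \eqref{eq:ramare} to $\lambda^2$ with $P=\exp(\LL^{3/4})$ and $Q=\exp(\LL^{7/8})$, so that $\gamma=\LL^{-1/8}$. By Lemma~\ref{lem:ramare}, only $(\lambda^2)^\sharp$ remains. Let $S_R$ be the part of its sum with $R<p\le2R$, where $P\le R\le Q$. Cauchy--Schwarz in $m$, followed by Lemma~\ref{lem:fourth} and \eqref{eq:vino}, gives
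\begin{align*}
|S_R|^2&\ll\sum_{m\le N/R}\lambda(m)^4\sum_{p\le2R}\lambda(p)^4\sum_{|j|\le R}\min\Big(\frac NR,\frac1{\|2jx\|}\Big)\\
&\ll Ne^{O(\LL^{1/2})}\Big(\frac Rq+1\Big)\Big(\frac NR+q\LL\Big)\ll N^2e^{O(\LL^{1/2})}P^{-1}.
\end{align*}
We sum over $O(\LL)$ values of $R$ and use \eqref{eq:cu}.
\end{proof}

\section{High moments of the number of prime factors}\label{sec:moments}
For an integer $0\le j\le3\LL$, let
\[
X_j(n)=\#\{p\in\Pc:n\equiv j\ (p)\}.
\]
Under $\nu$ this is a sum of independent Bernoulli variables. Denote its mean by $m_j$. The primes in $\Pc$ exceed $3\LL$, so \eqref{eq:nu} gives
\begin{equation}\label{eq:means}
\tfrac32\ell-o(1)\le m_0\le20\ell+o(1),\qquad m_j=\sum_{p\in\Pc}\frac{1-\nu(p)}{p-1}\le\ell+o(1)\quad(j\ge1).
\end{equation}

\begin{lemma}[High moment estimate]\label{lem:moment}
There is an absolute constant $C$ such that, for $N\ge T^{1/10}$ and integers $1\le k\le\ell$,
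\[
\sum_{n\le N}\lambda(n)^2(X_j(n)-m_j)^{2k}\ll c_uN(Ck\ell)^k.
\]
\end{lemma}
\begin{proof}
Expanding the power gives a linear combination of indicator functions of progressions. Since $k\le\log\LL$, their moduli are at most $\exp(2k\LL^{3/4})=T^{o(1)}$, and the absolute values of the coefficients add up to at most $(|\Pc|+m_j)^{2k}=T^{o(1)}$. By Lemma~\ref{lem:ap}, the sum equals
\[
c_uN\Big(\int(X_j-m_j)^{2k}d\nu+O(T^{-\delta/2})\Big).
\]
Independence gives $\int e^{\xi(X_j-m_j)}d\nu\le e^{m_j\xi^2}\le e^{21\ell\xi^2}$ for $|\xi|\le1$. We take $\xi=\sqrt{k/\ell}$ and use $v^{2k}\le(2k)!\,\xi^{-2k}\cosh(\xi v)$. This bounds the integral by $(4e^{21}k\ell)^k$.
\end{proof}

\begin{prop}\label{prop:shift}
There is an absolute constant $0<c_1\le1$ such that, for $N\ge T^{1/10}$ and $1\le j\le3\LL$,
\[
\sum_{n\le N}|\lambda(n)\lambda(n+j)|\ll c_uN\LL^{-c_1}.
\]
\end{prop}
\begin{proof}
For $i\in\{0,j\}$, let $E_i$ be the set of $n\le2N$ with $|X_i(n)-m_i|\ge\ell/5$. Lemma~\ref{lem:moment} with $k=\lfloor\ell/(25eC)\rfloor$ and (S) give
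\[
\sum_{n\in E_i}\lambda(n)^2\ll c_uN(25Ck/\ell)^k\le c_uNe^{-k}\ll c_uN\LL^{-2c_1}
\]
for a suitable $c_1$. Now $X_0(n)=X_j(n+j)$, whereas $m_0-m_j\ge2\ell/5$ by \eqref{eq:means}. Hence every $n\le N$ satisfies $n\in E_0$ or $n+j\in E_j$. We apply Cauchy--Schwarz to each of the two cases.
\end{proof}

\section{Bounds for long Dirichlet polynomials}
Fix a smooth function $V$ supported in $[1/2,2]$ and put
\[
M(N,H)=\sup_{x\in\R,\ |t_0|\le2T}\frac1{c_uN^2}\int_{|t-t_0|\le H}\Big|\sum_n\lambda(n)e(nx)V\Big(\frac nN\Big)n^{-it}\Big|^2dt.
\]
By \eqref{eq:mvt} and Lemmas~\ref{lem:ap} and~\ref{lem:fourth}, we have the trivial bound
\begin{equation}\label{eq:trivial}
M(N,H)\ll\begin{cases}1+H/N,&N\ge T^{1/4},\\T^\eps(1+H/N),&1\le N<T^{1/4},\end{cases}
\end{equation}
and this needs no restriction on $t_0$. We improve on it when $H$ is smaller than $N$.

\begin{prop}\label{prop:long}
For $T^{1/4}\le N\le T$ and $h\ge2$,
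\[
M(N,N/h)\ll\Xi(h):=\frac1h+\min\Big(\LL^{-c_1},\frac{(\log\LL)^2}{(\log h)^2}\Big)+\LL^{-4/3}.
\]
\end{prop}

\subsection{Preparing for the proof}
Let $T^{1/4}\le N\le T$ and $2\le h\le\exp(\LL^{3/4})$. We call the intervals $(y,ye^{h/N}]$ \emph{windows}. For $y\le2N$ they have length at most $3h$. For a sequence $b$, set
\[
\|b\|_h^2=\frac1{c_uh^2}\int_{N/4}^{2N}\Big|\sum_{y<n\le ye^{h/N}}b(n)\Big|^2\frac{dy}y.
\]
If each of these windows contains $O(\beta h)$ points of the support of $b$, then Cauchy--Schwarz gives
\begin{equation}\label{eq:cs}
\|b\|_h^2\ll\frac\beta{c_uN}\sum_{n\le3N}|b(n)|^2.
\end{equation}
For finitely supported $b$ and $\Delta>0$, Plancherel's formula reads
\begin{equation}\label{eq:planch}
\int_0^\infty\Big|\sum_{y<n\le ye^\Delta}b(n)\Big|^2\frac{dy}y=\frac1{2\pi}\int_\R\Big|\sum_nb(n)n^{-it}\Big|^2\frac{\sin^2(\Delta t/2)}{(t/2)^2}dt.
\end{equation}
The kernel is $\gg\Delta^2$ for $|t|\le1/\Delta$, which is Gallagher's lemma. On a window we have $V(n/N)=V(y/N)+O(h/N)$. Taking $\Delta=h/N$, we conclude that
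\begin{equation}\label{eq:gallagher}
\frac1{c_uN^2}\int_{|t-t_0|\le N/h}\Big|\sum_n\lambda(n)e(nx)V\Big(\frac nN\Big)n^{-it}\Big|^2dt\ll\|b\|_h^2+\frac{h^2}{N^2},
\end{equation}
where from now on $b(n)=\lambda(n)e(nx)n^{-it_0}$. The left-hand side only grows when $h$ decreases, so on the right we may replace $h$ by any $h'\in[2,h]$.

\subsection{The two ranges}
\begin{lemma}[Short windows]\label{lem:short}
For $2\le h\le\LL$ we have $M(N,N/h)\ll h^{-1}+\LL^{-c_1}$.
\end{lemma}
\begin{proof}
Opening the square gives
\[
\|b\|_h^2\ll\frac1{c_uhN}\sum_{0\le j\le3h}\ \sum_{n\le3N}|\lambda(n)\lambda(n+j)|.
\]
We use Lemma~\ref{lem:ap} for $j=0$ and Proposition~\ref{prop:shift} for $j\ge1$.
\end{proof}

\begin{lemma}[Long windows]\label{lem:longw}
For $P_0^4\le h\le\exp(\LL^{3/4})$ we have $M(N,N/h)\ll(\log\LL/\log h)^2$.
\end{lemma}
\begin{proof}
Put $W=\LL^{10}$ and write $x=a/q+\vartheta$ with $(a,q)=1$, $q\le h/W$ and $|\vartheta|\le W/(qh)$. This fraction is unrelated to the one in \eqref{eq:dirichlet}. Let $h'=h$ if $q>W$, and $h'=h/W^2$ if $q\le W$. Apply \eqref{eq:ramare} to $\lambda$ with $P=P_0$ and $Q=h^{1/4}$. Then $h'\ge Q^3$ and $\LL^{-1}\le\gamma\ll\log\LL/\log h$. By \eqref{eq:gallagher}, it suffices to show that $\|b\|_{h'}^2\ll\gamma^2$.

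By Lemma~\ref{lem:ramare} and \eqref{eq:cs} with $\beta=\gamma$, the part of $b$ coming from $\lambda\mathbf 1_\Rc$ has squared norm $O(\gamma^2)$. With $\beta=1$, the part coming from $\lambda^\flat$ has squared norm $O(\LL^{-10})$. For $n\le3N$, the part coming from $\lambda^\sharp$ is a sum of $O(\LL)$ sequences
\[
b_R(n)=e(nx)\sum_{pm=n}\alpha_p\beta_m,\qquad\alpha_p=\lambda(p)p^{-it_0},\qquad\beta_m=\frac{\lambda(m)m^{-it_0}}{\omega(m)+1}.
\]
Here $P\le R\le Q$, the prime $p$ lies in $(R,\min(2R,Q)]$, and $m\le3N/R$. We have $\sum|\alpha_p|^2\ll R$ by \eqref{eq:mertens} and $\sum|\beta_m|^2\ll c_uN/R$ by Lemma~\ref{lem:ap}. The lemma follows from the triangle inequality once we show that
\begin{equation}\label{eq:bR}
\|b_R\|_{h'}^2\ll\LL^{-9}.
\end{equation}

\emph{Minor arcs: $q>W$.} We apply Cauchy--Schwarz in $p$ and replace $y$ by $py$. By positivity we then extend the integral to all $y>0$ and the sum to all integers $k\in(R,2R]$. This gives
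\begin{align*}
c_uh^2\|b_R\|_h^2&\ll R\sum_{R<k\le2R}\int_0^\infty\Big|\sum_{y<m\le ye^{h/N}}\beta_me(kmx)\Big|^2\frac{dy}y\\
&\ll R\cdot\frac hN\sum_m|\beta_m|^2\sum_{|j|\le4h/R}\min(R,\|jx\|^{-1}).
\end{align*}
By \eqref{eq:vino},
\[
\|b_R\|_h^2\ll\frac1q+\frac\LL R+\frac Rh+\frac{q\LL}h\ll\LL^{-9}.
\]

\emph{Major arcs: $q\le W$.} Since $h'\geq R$, Cauchy--Schwarz gives
\begin{equation}\label{eq:beta}
\int_0^\infty\Big(\sum_{y<m\le ye^{h'/N}}|\beta_m|\Big)^2\frac{dy}y\ll\frac{h'}R\cdot\frac{h'}N\sum_m|\beta_m|^2\ll\frac{c_uh'^2}{R^2}.
\end{equation}
On a window we have $e(n\vartheta)=e(y\vartheta)+O(1/W)$. By \eqref{eq:beta} and $\sum|\alpha_p|\ll R$, the error contributes $O(1/W)$ to $\|b_R\|_{h'}$. So we may replace $x$ by $a/q$.

Now restrict $p$ to a class $r$ modulo $q$. The sequence becomes a Dirichlet convolution, with Dirichlet polynomial $A(t)B(t)$, where
\[
A(t)=\sum_{p\equiv r\ (q)}\alpha_pp^{-it},\qquad B(t)=\sum_m\beta_me(arm/q)m^{-it}.
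\]
We insert this into \eqref{eq:planch}. For $|t|\le T^3/4$ we bound $A(t)$ by \eqref{eq:primeap}, and the remaining integral of $|B(t)|^2$ by \eqref{eq:planch} and \eqref{eq:beta}. For $|t|>T^3/4$ we use $|A(t)B(t)|^2\ll c_uN^2$. Each class thus has squared norm $O(\LL^{-194}+N^2T^{-3})$. There are at most $W$ classes, and \eqref{eq:bR} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:long}]
The function $M(N,N/h)$ is non-increasing in $h$. Lemma~\ref{lem:short} therefore gives the bound $h^{-1}+\LL^{-c_1}$ for all $h\ge2$. Likewise, Lemma~\ref{lem:longw} gives the bound $(\log\LL/\log h)^2+\LL^{-4/3}$ for all $h\ge P_0^4$. For $h<P_0^4$ this second bound follows from \eqref{eq:trivial}.
\end{proof}

\section{The restricted mass}
We now prove Theorem~\ref{thm:main}. By Lemma~\ref{lem:D} we may take $D=T^{1-\delta/4}$, as in Proposition~\ref{prop:diag}. Implied constants may also depend on $\tau$. The bulk and the edge are separated by the parameter
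\[
\kappa=\LL^{-c_1/5}.
\]

\subsection{Contribution from the edge}
\begin{lemma}\label{lem:edge}
We have $\int_{|t|\ge(1-\kappa)T}|F(t)|^2dt\ll\kappa^{1/8}$.
\end{lemma}
\begin{proof}
Since $f$ is real, we may assume that $t>0$. For $t\ge(1+\kappa)T$, we take $\sigma=1$ in \eqref{eq:F}. Then \eqref{eq:stirling} and the decay of $\widetilde\psi$ give $F(t)\ll(t-T)^{-10}$, which is negligible. We cover the rest by the sets
\[
\mathcal T_H=\{t:H\le1+|t-T|<2H\},\qquad H=1,2,4,\ldots,\quad H\le2\kappa T.
\]
On $\mathcal T_H$ we have $\mathcal N(t)\asymp N_H:=\sqrt{TH}$. Put $h=N_H/H=\sqrt{T/H}$.

A smooth dyadic partition of unity in $n$ splits \eqref{eq:F} into pieces $F_N$ with $N/2\le n\le2N$. In $F_N$ we take $\sigma=-1/4$ if $N\le N_H$ and $\sigma=3/4$ otherwise, and we absorb the factor $(n/N)^{-1/2-\sigma}$ into the weight $V$. Write $z=\sigma+iv$. By \eqref{eq:stirling} and \eqref{eq:slow}, for $t\in\mathcal T_H$,
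\[
\widetilde\psi(-z)G(\tfrac12+it+z)\ll_Ac_u^{-1/2}N_H^{\sigma-1/2}(1+|v|)^{-A}.
\]
We apply Minkowski's inequality in $v$. For $|v|\le T$ we take $t_0=T+v$, and for $|v|>T$ we use the trivial bound. This gives
\[
\|F_N\|_{L^2(\mathcal T_H)}\ll(N/N_H)^{1/2-\sigma}\big(M(N,2H)^{1/2}+T^{-1}\big).
\]

Suppose that $h^{-1/2}\le N/N_H\le h^{1/2}$. Then $T^{1/4}\le N\le T$ and $N/(2H)\ge\sqrt h/2$. By Proposition~\ref{prop:long}, these $N$ contribute $O(\Xi(\sqrt h/2)^{1/2})$ in total. For the other $N$ we use \eqref{eq:trivial}. As $H\le N_H$, it bounds the norm by $\min(N/N_H,N_H/N)^{1/4}$, with an extra factor $T^\eps$ if $N<T^{1/4}$. Since $N_H\ge T^{1/2}$, we obtain
\[
\int_{\mathcal T_H}|F(t)|^2dt\ll\Xi(\sqrt h/2)+h^{-1/4}+T^{-1/10}.
\]
As $H$ varies, $h$ runs through $O(\LL)$ terms of a geometric progression, all of them $\gg\kappa^{-1/2}$. The total is therefore
\[
\ll\kappa^{1/8}+\sum_{j\ge1}\min\Big(\LL^{-c_1},\frac{(\log\LL)^2}{j^2}\Big)+\LL^{-1/3}\ll\kappa^{1/8}+\LL^{-c_1/2}\log\LL+\LL^{-1/3}\ll\kappa^{1/8}.\qedhere
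\]
\end{proof}

\subsection{Contribution from the bulk}
Let $\Omega\colon\R\to[0,1]$ be smooth, equal to $1$ for $|\xi|\le1-\kappa$ and to $0$ for $|\xi|\ge1-\kappa/2$, with $\Omega^{(j)}\ll_j\kappa^{-j}$.

\begin{lemma}\label{lem:bulk}
The integral
\[
\frac1{2\pi}\int_\R\Omega(t/T)|F(t)|^2\cos(\tau t/T)\,dt
\]
equals the main term of Theorem~\ref{thm:main} up to $O(\kappa^{1/2}+\LL^{-1/8})$.
\end{lemma}
\begin{proof}
Let $|t|\le(1-\kappa/2)T$ and put $N_t=\sqrt{T^2-t^2}/(2\pi)$. For $|v|\le T^{1/4}$, Stirling's formula gives
\[
|G(\tfrac12+it)|^2=\frac{1+O(1/(\kappa T))}{c_u\sqrt{T^2-t^2}},\qquad\frac{G(\frac12+it+iv)}{G(\frac12+it)}=N_t^{iv}\Big(1+O\Big(\frac{1+v^2}{\kappa T}\Big)\Big).
\]
The terms $n>T^{11/10}$ in \eqref{eq:F} are negligible, as we see by taking $\sigma$ large. For the others we take $\sigma=0$, and Mellin inversion gives
\[
\Phi_t(n)=G(\tfrac12+it)\big(\psi(N_t/n)+O(1/(\kappa T))\big).
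\]
Thus, as in the Eisenstein case \cite[Sec.~2]{You18},
\[
F(t)=G(\tfrac12+it)\big(S(t)+O(T^{-1/3})\big),\qquad S(t)=\sum_n\frac{a(n)}{n^{1/2+it}}\psi\Big(\frac{N_t}n\Big).
\]
It is enough to evaluate
\begin{equation}\label{eq:bulk}
\frac1{2\pi c_u}\int_{-1}^1\frac{\Omega(\xi)\cos(\tau\xi)}{\sqrt{1-\xi^2}}|S(T\xi)|^2d\xi.
\end{equation}
Indeed, the evaluation shows that \eqref{eq:bulk} is bounded for $\tau=0$, and then Cauchy--Schwarz bounds the effect of the errors above by $O(T^{-1/4})$.

We open the square. The two variables satisfy $\sqrt\kappa\,T\ll m,n\ll T$, so that $T|\log(m/n)|\gg|m-n|$. For $m\ne n$, two integrations by parts bound the integral over $\xi$ by $O(\kappa^{-3}|m-n|^{-2})$. We use Proposition~\ref{prop:shift} when $|m-n|\le\LL$, and Cauchy--Schwarz otherwise. The off-diagonal terms contribute
\[
\ll\frac{\kappa^{-7/2}}{c_uT}\sum_{1\le j\ll T}\frac1{j^2}\sum_{n\ll T}|\lambda(n)\lambda(n+j)|\ll\kappa^{-4}\LL^{-c_1}=\kappa.
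\]

On the diagonal we have $|a(n)|^2=2\lambda(n)^2(1+w_u\Re e(2nx))$. Lemma~\ref{lem:ap}, Proposition~\ref{prop:diag} and partial summation give
\[
\sum_n\frac{|a(n)|^2}n\psi\Big(\frac{N_t}n\Big)^2=2c_u\int_0^\infty\psi(y)^2\Big(1+w_uB_q\cos\frac{2\pi\theta N_t}y\Big)\frac{dy}y+O(c_u\LL^{-1/8}).
\]
We insert this into \eqref{eq:bulk} and remove $\Omega$ at the cost of $O(\kappa^{1/2})$. With $\xi=\cos\phi$ we have $2\pi N_t=T\sin\phi$. The lemma now follows from the identity
\[
\frac1\pi\int_0^\pi\cos(\tau\cos\phi)\cos(r\sin\phi)\,d\phi=J_0\big(\sqrt{\tau^2+r^2}\big),
\]
applied with $r=0$ and with $r=\theta T/y$.
\end{proof}

\subsection{Putting everything together}
We split \eqref{eq:parseval} by means of $\Omega(t/T)$ and $1-\Omega(t/T)$. Lemma~\ref{lem:bulk} evaluates the first part and Lemma~\ref{lem:edge} bounds the second. The total error is $O(\kappa^{1/8}+\LL^{-1/8})$. This proves Theorem~\ref{thm:main} with $c=c_1/40$, and with it Theorems~\ref{thm:grh} and~\ref{thm:uncond}. \qed

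\begin{thebibliography}{MRT15}
\bibitem[DI82]{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982).
\bibitem[EMS84]{EMS} P. D. T. A. Elliott, C. J. Moreno and F. Shahidi, \emph{On the absolute value of Ramanujan's $\tau$-function}, Math. Ann. 266 (1984).
\bibitem[GJ78]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).
\bibitem[GRS13]{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).
\bibitem[HL94]{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. 140 (1994).
\bibitem[Hol09]{Hol} R. Holowinsky, \emph{A sieve method for shifted convolution sums}, Duke Math. J. 146 (2009).
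\bibitem[Hua26]{Hua} B. Huang, \emph{Effective quantum unique ergodicity on the modular surface}, arXiv:2612.22318.
\bibitem[Hum24]{Hum} P. Humphries, \emph{Restricted arithmetic quantum unique ergodicity}, lecture slides, May 2024.
\bibitem[HT24]{HT} P. Humphries and J. Thorner, \emph{New variants of arithmetic quantum ergodicity}, arXiv:2403.14591.
\bibitem[IK04]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem[Kim03]{Kim} H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, with appendices by D. Ramakrishnan and by H. Kim and P. Sarnak, J. Amer. Math. Soc. 16 (2003).
\bibitem[KS02a]{KSa} H. Kim and F. Shahidi, \emph{Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$}, Ann. of Math. 155 (2002).
\bibitem[KS02b]{KSb} H. Kim and F. Shahidi, \emph{Cuspidality of symmetric powers with applications}, Duke Math. J. 112 (2002).
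\bibitem[Li10]{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).
\bibitem[Lin06]{Lin} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).
\bibitem[MR16]{MR} K. Matom\"aki and M. Radziwi{\l}{\l}, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016).
\bibitem[MRT15]{MRT} K. Matom\"aki, M. Radziwi{\l}{\l} and T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory 9 (2015).
\bibitem[MV77]{MV} H. L. Montgomery and R. C. Vaughan, \emph{Exponential sums with multiplicative coefficients}, Invent. Math. 43 (1977).
\bibitem[Ram00]{Ram} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\SL(2)$}, Ann. of Math. 152 (2000).
\bibitem[Sou09]{Sou09} K. Soundararajan, \emph{Moments of the Riemann zeta function}, Ann. of Math. 170 (2009).
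\bibitem[Sou10]{Sou10} K. Soundararajan, \emph{Quantum unique ergodicity for $\SL_2(\Z)\backslash\mathbb H$}, Ann. of Math. 172 (2010).
\bibitem[ST19]{ST} K. Soundararajan and J. Thorner, \emph{Weak subconvexity without a Ramanujan hypothesis}, Duke Math. J. 168 (2019).
\bibitem[SZ26a]{SZa} Q. Sun and Q. Zhang, \emph{Quantum variance for Hecke--Maass cusp forms on the vertical geodesic}, arXiv:2610.27454.
\bibitem[SZ26b]{SZb} Q. Sun and Q. Zhang, \emph{Restricted quantum unique ergodicity under generalized Lindel\"of conjecture}, arXiv:2611.10676.
\bibitem[You16]{You16} M. P. Young, \emph{The quantum unique ergodicity conjecture for thin sets}, Adv. Math. 286 (2016), arXiv:1306.1554.
\bibitem[You18]{You18} M. P. Young, \emph{Equidistribution of Eisenstein series on geodesic segments}, Adv. Math. 340 (2018), arXiv:1711.03944.
\bibitem[Zen26a]{ZenNodal} P. Zenz, \emph{Quantitative nodal domain count for Maass forms}, arXiv:2610.31857.
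\bibitem[Zen26b]{Zen} P. Zenz, \emph{Effective quantum unique ergodicity for Hecke--Maass cusp forms}, arXiv:2612.24668.
\end{thebibliography}

\end{document}
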